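\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\RR}{\mathbb R}
\newcommand{\bA}{\mathbb A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\fe}{\mathfrak e}
\newcommand{\Si}{\Sigma}
\newcommand{\La}{\Lambda}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title{Optimal wall thickness for monopoles of large charge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $SU(2)$ monopoles on $\RR^3$ of unit mass and unbounded charge~$N$. Bolognesi's magnetic bag picture predicts monopoles of size~$N$ that are abelian outside a wall of thickness~$\sqrt N$. Taubes reached this thickness for the round sphere up to powers of~$\log N$, which his construction requires. Our first main result gives walls of thickness $O(\sqrt N)$, with no logarithmic loss, along any smooth closed connected surface. Our second main result is a matching lower bound, valid for every monopole of large charge. The main tool is a gluing theorem in which the separation between the constituents, measured in units of their size, is an absolute constant independent of their number. As a byproduct, the least possible value of the maximum of the curvature in charge~$N$ is comparable to~$1/N$.
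\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Bolognesi's magnetic bags~\cite{B} describe the most compact way of assembling a large number of monopoles. In this picture, which was developed in~\cite{LW,H,M,HPS}, a closed surface separates a region where the Higgs field almost vanishes from a region where the solution is almost abelian. All the nonlinear behavior takes place in a wall along the surface. For unit mass and charge~$N$, the surface has diameter of order~$N$ and the wall is predicted to have thickness of order~$\sqrt N$.

To formulate this prediction, we identify $\mathfrak{su}(2)$ with Euclidean $\RR^3$, the bracket being the cross product. The Bogomolny equations for a connection $A$ and a Higgs field $\Phi:\RR^3\to\mathfrak{su}(2)$ are
\begin{equation}\label{bog}
*F_A=d_A\Phi\,.
\end{equation}
By a \emph{monopole of mass $m$ and charge $N$} we mean a smooth solution with
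\[
|\Phi(x)|=m-\frac N{|x|}+o(|x|^{-1})
\]
at infinity. These are the usual solutions of finite energy, and $N$ is the degree of $\Phi/|\Phi|$ on large spheres; see~\cite[Theorems IV.10.3 and IV.10.5]{JT} and Lemma~\ref{L.id} below.

\begin{remark}
The rescaling $\Phi(x)\mapsto\lambda\Phi(\lambda x)$, with $A$ pulled back accordingly, multiplies the mass by $\lambda$ and preserves the charge. We call a monopole \emph{normalized} if $m=N$. In these units the bag has a fixed size and the predicted thickness is~$N^{-1/2}$.
\end{remark}

To a normalized monopole we associate the function and the measure
\[
h:=\frac{|\Phi|}N\,,\qquad \sigma:=\frac1{4\pi}\Delta h\,.
\]
The \emph{charge measure} $\sigma$ is a probability measure. Away from the zeros of $\Phi$ its density is $|[\Phi,F_A]|^2/(4\pi N|\Phi|^3)$, so it records where the solution fails to be abelian.

Throughout, $\Si\subset\RR^3$ is a smooth closed connected embedded surface, of any genus, dilated so as to have unit capacity. Thus the continuous function $U$ that equals~$1$ inside $\Si$, is harmonic outside and vanishes at infinity is asymptotic to~$1/|x|$. The \emph{magnetic bag} bounded by $\Si$ is described by
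\[
h_\Si:=1-U\,,\qquad \mu:=\frac1{4\pi}\Delta h_\Si\,,
\]
and $\mu$ is the equilibrium measure of~$\Si$. We measure the \emph{thickness of the wall} of a normalized monopole by
\[
\cW(A,\Phi):=\int_{\RR^3}\dist(x,\Si)\,d\sigma(x)\,.
\]

The thickness $N^{-1/2}$ belongs to the list of properties by which Taubes describes a bag solution~\cite[Section 1]{T}. The closest approach to it that we know of is his theorem, which in our units implies the following.

\begin{theorem}[Taubes {\cite[Theorem 1.4]{T}}]\label{T.taubes}
For all large $N$ there is a normalized monopole of charge $N$ such that $h\leq CN^{-1/2}(\log N)^{21}$ on the unit ball. The zeros of its Higgs field lie in a spherical shell of thickness $CN^{-1/2}(\log N)^{16}$, at distance at most $CN^{-1/2}(\log N)^{21}$ from the unit sphere.
\end{theorem}

Taubes points out that the exponent can probably be lowered, but that his construction needs some power of $\log N$. The limiting form of Bolognesi's conjecture~\cite{H,HPS} asks only for convergence to the bag and says nothing about the size of the wall. It has recently been proved by Sun and Wang~\cite{SW}, who also allow nested surfaces.

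In this paper we settle the question of the thickness. Our results can be summarized in two statements:
\begin{enumerate}
\item Every surface $\Si$ carries walls of thickness $O(N^{-1/2})$ (Theorem~\ref{T.upper}).
\item No sequence of monopoles has thinner walls (Theorem~\ref{T.lower}).
\end{enumerate}
To our knowledge, neither was known for any surface, the sphere included.

Our starting point is the work of Enciso, Peralta-Salas and Torres de Lizaur~\cite{EPT} on Seiberg--Witten solutions with unbounded energy. To realize a given limiting measure, they replace it by Dirac masses and place a vortex at each of them. They then use a Frostman bound to decide how many vortices of a given size can be accommodated, and they control the solutions by pointwise estimates that do not involve the total energy. We follow this scheme for the $2$-Frostman measure~$\mu$. The obstacle is that vortices exist for any configuration of points, whereas monopoles must be glued. At the thickness $N^{-1/2}$ the size of the cores is comparable to their distance, so the gluing errors do not become small as $N\to\infty$, and there are $N$ of them.

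\subsection{Walls of optimal thickness}

Our first main result produces the solutions that Lee and Weinberg~\cite{LW} call abelian bags, in which the zeros of the Higgs field form a quasiregular net along the surface.

\begin{theorem}\label{T.upper}
There are constants $C,c>0$, depending only on $\Si$, such that for all large $N$ there is a normalized monopole of charge $N$ with the following properties:
\begin{enumerate}
\item $|h-h_\Si|\leq CN^{-1/2}$ on $\RR^3$.
\item For all $t\geq0$,
\[
\sigma\big(\{x:\dist(x,\Si)\geq tN^{-1/2}\}\big)\leq Ce^{-ct}\,.
\]
In particular, $\cW(A,\Phi)\leq CN^{-1/2}$.
\item $\Phi$ has exactly $N$ zeros. They are nondegenerate, their mutual distances are at least $cN^{-1/2}$, and the Hausdorff distance between $\Phi^{-1}(0)$ and $\Si$ is at most $CN^{-1/2}$.
\item $|F_A|\leq CN$ on $\RR^3$.
\end{enumerate}
\end{theorem}

When $\Si$ is the unit sphere, items (i) and (iii) remove all the logarithms from Theorem~\ref{T.taubes}.

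\subsection{Absence of thinner walls}

Our second main result is an a priori estimate. It makes no assumption on how the monopole was obtained or on where its zeros are.

\begin{theorem}\label{T.lower}
There is a constant $c>0$, depending only on $\Si$, such that every normalized monopole of large enough charge $N$ satisfies
\[
\int h\,d\mu\geq cN^{-1/2}\,,\qquad \sup|h-h_\Si|\geq cN^{-1/2}\,,\qquad \cW(A,\Phi)\geq cN^{-1/2}\,.
\]
\end{theorem}

Hence the infimum of $\cW$ over all normalized monopoles of charge $N$ is comparable to~$N^{-1/2}$. We do not determine the best constant.

\subsection{A gluing theorem for arbitrarily many monopoles}

Given $M>0$ and distinct points $p_1,\dots,p_N\in\RR^3$, we set
\[
r_j:=|x-p_j|\,,\quad \rho:=\min_j r_j\,,\quad \phi:=M-\sum_j\frac1{r_j}\,,\quad m_j:=M-\sum_{i\neq j}\frac1{|p_i-p_j|}\,.
\]
The number $m_j$ is the mass seen by a monopole placed at $p_j$, whose core then has size~$1/m_j$. We say that the configuration is \emph{$\La$-admissible} if, for all $j$,
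\begin{equation}\label{adm}
1\leq m_j\leq 3\,,\qquad \sum_{i\neq j}|p_i-p_j|^{-3}\leq\La^{-3}\,.
\end{equation}

\begin{theorem}\label{T.glue}
There are absolute constants $\La$ and $C$ such that, for any $\La$-admissible configuration, there is a monopole of mass $M$ and charge $N$ satisfying:
\begin{enumerate}
\item $\big||\Phi|-(\phi+\rho^{-1})\big|\leq C$ and $|F_A|\leq C$ on $\RR^3$.
\item $\Phi$ has one nondegenerate zero in each ball $B(p_j,1)$, and no other zeros.
\item $\int_{\{\rho\geq t\}}\Delta|\Phi|\leq CNe^{-t/4}$ for all $t\geq0$.
\end{enumerate}
\end{theorem}

The approximate solution that we use is Taubes's~\cite{JT,T}, and the new ingredient is the linear theory. A correction made at one core generally creates a dipole field of size $r_j^{-2}$, and along a surface these sizes add up to a multiple of~$\log N$. We cancel each dipole with the four zero modes of the core that creates it. This leaves a field of size $r_j^{-3}$, which is summable along a surface, and it explains the exponent in~\eqref{adm}. Translations of the cores also appear as parameters in Foscolo's construction of periodic monopoles~\cite{F}, where the charge is fixed.

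\subsection{Structure of the paper}

Section~\ref{S.setting} collects some identities and recalls the charge one solution. In Section~\ref{S.max} we prove a maximum principle for admissible configurations, which is used in Section~\ref{S.glue} to establish Theorem~\ref{T.glue}. Theorems~\ref{T.upper} and~\ref{T.lower} are proved in Sections~\ref{S.upper} and~\ref{S.lower}. Section~\ref{S.curv} contains the application to the curvature.

\section{Setting and preliminary results}\label{S.setting}

\subsection{The charge measure and a useful identity}

We write $U^\nu(x):=\int|x-y|^{-1}d\nu(y)$ for the potential of a measure~$\nu$, so that $U=U^\mu$. By boundary regularity and Hopf's lemma, $h_\Si$ is Lipschitz and $\mu=f\,dS$ with $f$ smooth and positive on~$\Si$. In particular,
\begin{equation}\label{frost}
\mu(B(x,s))\leq Cs^2
\end{equation}
for all $x$ and $s$. The reverse inequality holds, with another constant, if $x\in\Si$ and $s\leq\operatorname{diam}\Si$.

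\begin{lemma}\label{L.id}
For any normalized monopole, $\sigma$ is a probability measure, $h=1-U^\sigma$ and $\int|F_A|^2=4\pi N^2$. Moreover,
\begin{equation}\label{recip}
\int h\,d\mu=\int h_\Si\,d\sigma
\end{equation}
and
\begin{equation}\label{energy}
\int_{\RR^3}\Big(\frac{|F_A|^2}{N^2}-|\nabla h|^2\Big)+\int_{\RR^3}|\nabla h-\nabla h_\Si|^2=8\pi\int h\,d\mu\,,
\end{equation}
where both integrands on the left are nonnegative.
\end{lemma}

\begin{proof}
The Bianchi identity gives $\nabla_A^*\nabla_A\Phi=0$. Hence $\Delta|\Phi|^2=2|F_A|^2$ and, by Kato's inequality, $|\Phi|$ is subharmonic and $|\nabla|\Phi||\leq|F_A|$. By the Riesz decomposition, a continuous subharmonic function $v=a-b/|x|+o(|x|^{-1})$ equals $a-U^\nu$ with $\nu=\Delta v/4\pi$. Averaging over large spheres shows that $\nu$ has mass~$b$. Applying this to $h$ and $h^2$ yields the first three assertions.

Both sides of~\eqref{recip} equal $1-\int U^\sigma d\mu$. To get~\eqref{energy}, expand the square and use the formula $\int\nabla U^\nu\cdot\nabla U^{\mu}=4\pi\int U^\nu d\mu$ for $\nu=\sigma$ and $\nu=\mu$. The left-hand side becomes $4\pi-8\pi\int U^\sigma d\mu+4\pi$, as claimed.
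\end{proof}

\subsection{The linearized equations}

A variation of a pair $\bA=(A,\Phi)$ is a pair $a=(b,\varphi)$ formed by a $1$-form and a function with values in $\mathfrak{su}(2)$. We regard it as a section of $\RR^4\otimes\mathfrak{su}(2)$, and we define
\begin{gather*}
\cD_Aa:=(*d_Ab-d_A\varphi,\,-d_A^*b)\,,\qquad D_\bA:=\cD_A+\ad_\Phi\,,\\
Q(a,a):=\big(\tfrac12*[b\wedge b]-[b,\varphi],\,0\big)\,.
\end{gather*}
Then $\bA+a$ solves~\eqref{bog} whenever
\begin{equation}\label{nonlin}
D_\bA a+Q(a,a)=-\fe\,,\qquad \fe:=(*F_A-d_A\Phi,\,0)\,.
\end{equation}
The operator $\cD_A$ is elliptic. Its flat version $\cD$, acting on $\RR^4$-valued functions, satisfies $\cD^2=-\Delta$. Wherever $\bA$ solves~\eqref{bog}, the formal adjoint $D_\bA^*=\cD_A-\ad_\Phi$ obeys the Weitzenb\"ock formula~\cite[Chapter IV]{JT}
\begin{equation}\label{weitz}
D_\bA D_\bA^*=L_\bA:=\nabla_A^*\nabla_A-\ad_\Phi^2\,,
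\end{equation}
where $L_\bA$ acts separately on each of the four components.

We call a pair \emph{abelian} if there is a parallel unit section $\tau$ of which $\Phi$ is a multiple. We then split $a=a^\parallel\tau+a^\perp$, with $a^\parallel$ an $\RR^4$-valued function and $a^\perp$ orthogonal to~$\tau$. For an abelian pair the operators $D_\bA$, $D_\bA^*$ and $L_\bA$ preserve the splitting, and they act on $a^\parallel$ as $\cD$, $\cD$ and $-\Delta$. Since $[\tau,\tau]=0$, the symmetric bilinear form $Q$ satisfies
\begin{equation}\label{Q}
|Q(a,a')|\leq C(|a||a'^\perp|+|a^\perp||a'|)\,,\qquad |Q(a,a)^\parallel|\leq C|a^\perp|^2\,.
\end{equation}

Interior elliptic estimates will be applied on balls of radius at most~$1$ on which the curvature is uniformly bounded in~$C^1$. Working in a radial gauge, one sees that their constants are uniform.

\subsection{The charge one solution}

With $r:=|x|$ and $\tau:=-x/r$, the Prasad--Sommerfield monopole~\cite{PS} of mass $m$ is the pair $\bA^m$ given by
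\[
A^m=\Big(\frac{mr}{\sinh mr}-1\Big)[\tau,d\tau]\,,\qquad \Phi^m=\Big(m\coth mr-\frac1r\Big)\tau\,.
\]
The map $\Phi^m:\RR^3\to\mathfrak{su}(2)$ is a smooth embedding that vanishes at the origin. Away from the origin we write $\bA^m=\bA^m_{\rm ab}+w^m$, where
\[
\bA^m_{\rm ab}:=\big(-[\tau,d\tau],\,(m-r^{-1})\tau\big)
\]
is the Dirac monopole, an abelian solution. For $m\in[1,3]$ and $r\geq1$,
\begin{equation}\label{w}
|\Phi^m|\geq\coth1-1>\tfrac3{10}\,,\qquad |\nabla^kw^m|\leq Ce^{-r}\quad(0\leq k\leq3)\,.
\end{equation}

\section{A maximum principle for configurations with unbounded charge}\label{S.max}

In this section and the next we fix a $\La$-admissible configuration with $\La$ large, and all constants are independent of $N$, $M$, $\La$ and the points. Note that $|p_i-p_j|\geq\La$ for $i\neq j$. The function $\phi_j:=\phi+1/r_j$ is therefore harmonic on $B(p_j,\La)$, and $\phi_j(p_j)=m_j$.

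Termwise bounds on $\nabla\phi_j$ would deteriorate as $N\to\infty$. The next result shows that the values $m_j$ alone control $\phi$ everywhere.

\begin{proposition}\label{P.max}
If $\La$ is large enough, then:
\begin{enumerate}
\item $\phi\geq\frac23$ on $\{\rho\geq4\}$.
\item $|\nabla\phi_j|\leq C/\La$ on $B(p_j,\La/4)$ for all $j$.
\item $|\nabla\phi|\leq2$ on $\{\rho\geq1\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\theta$ be the infimum of $\phi$ on $\{\rho\geq4\}$. This set contains each sphere $\{r_j=\La/2\}$, so the harmonic function $\phi_j-\theta$ is nonnegative on $B(p_j,\La/2)$. Harnack's inequality gives
\begin{equation}\label{harnack}
|\nabla\phi_j|\leq \frac{C(m_j-\theta)}\La\qquad\text{on }B(p_j,\La/4)\,.
\end{equation}
Since $\phi<M$ and $\phi\to M$ at infinity, the minimum principle shows that $\theta$ is attained on some sphere $\{r_k=4\}$. Evaluating there,
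\[
\theta\geq m_k-\frac14-\frac{4C(m_k-\theta)}\La\,.
\]
For large $\La$ this forces $m_k-\theta\leq\frac13$, which proves~(i). Then $m_j-\theta\leq3$ for all~$j$, and (ii) follows from~\eqref{harnack}. Finally, $|\nabla\phi|$ is subharmonic on $\{\rho>1\}$, tends to $0$ at infinity, and is at most $1+C/\La$ on the boundary.
\end{proof}

The closed form $*d\phi$ has period $4\pi$ around each~$p_j$. It is thus the curvature of a connection on an oriented Euclidean plane bundle $V$ over $\RR^3\setminus\{p_1,\dots,p_N\}$. On $\RR\tau\oplus V$, this connection and the Higgs field $\phi\tau$ form an abelian solution, which we denote by~$\bA_{\rm ab}$. Proposition~\ref{P.max} allows us to invert its linearization on~$V$.

\begin{lemma}\label{L.ext}
Let $g$ be a measurable section of $\RR^4\otimes V$ over $E:=\{\rho>4\}$ with $|g|\leq e^{-\rho/4}$. There is a section $a\in W^{1,4}_{\rm loc}(E)$ of the same bundle, depending linearly on~$g$, such that $D_{\bA_{\rm ab}}a=g$ and $|a|\leq Ce^{-\rho/4}$ on $\{\rho\geq6\}$.
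\end{lemma}

\begin{proof}
Let $u\in H^1_0(E)$ be the solution of $(\nabla^*\nabla+\phi^2)u=g$. Kato's inequality gives $(-\Delta+\phi^2)|u|\leq|g|$. As $\phi\geq\frac23$ and $\rho$ is $1$-Lipschitz, the comparison principle yields
\[
|u(x)|\leq\int_{\RR^3}\frac{e^{-2|x-y|/3}}{4\pi|x-y|}\,e^{-\rho(y)/4}\,dy\leq Ce^{-\rho(x)/4}\,.
\]
We need a better bound where $\phi$ is large. Suppose that $\rho(x)\geq5$, and let $t$ be the infimum of $\phi$ on $B:=B(x,1)$. Then $\phi(x)\leq t+2\leq4t$. Comparing $|u|$ on $B$ with a radial solution of $(-\Delta+t^2)v=\sup_B|g|$, we find
\[
|u(x)|\leq t^{-2}\sup_B|g|+\frac t{\sinh t}\sup_B|u|\,.
\]
Therefore $\phi^2|u|$, and with it $|\nabla^*\nabla u|$, is at most $Ce^{-\rho/4}$ on $\{\rho\geq5\}$. Interior estimates give the same bound for $|\nabla u|$ on $\{\rho\geq6\}$. By~\eqref{weitz}, we can take $a:=D_{\bA_{\rm ab}}^*u$.
\end{proof}

\section{Gluing with uniform constants: proof of Theorem~\ref{T.glue}}\label{S.glue}

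We take $\La:=Re^R$, where $R$ is a large number that will be fixed at the end. Until then, the constants are also independent of~$R$. Let $\chi:[0,\infty)\to[0,1]$ be a smooth function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

The cancellation of the dipoles is contained in the following lemma, whose proof is postponed to Section~\ref{SS.lem}.

\begin{lemma}\label{L.core}
Let $m\in[1,3]$ and let $g$ be a measurable section with $|g|\leq e^{-r/4}$. There is a solution $a\in W^{1,4}_{\rm loc}(\RR^3)$ of $D_{\bA^m}a=g$, depending linearly on $g$, such that
\[
|a|\leq C(1+r)^{-3}\,,\qquad |a^\perp|\leq Ce^{-r/4}\,.
\]
\end{lemma}

We will sum these bounds as follows. If $p_i$ is closest to $x$, then $r_j\geq|p_i-p_j|/2$ for all $j$. By~\eqref{adm}, for any $s\geq1$,
\begin{equation}\label{sums}
\sum_{j:\,r_j\geq s}r_j^{-3}\leq s^{-3}+8\La^{-3}\,,\qquad S:=\sum_j(1+r_j)^{-3}\leq2\,.
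\end{equation}

\subsection{Step 1: the approximate solution}

Let $\bA_j=\bA_{j,\rm ab}+w_j$ be the monopole $\bA^{m_j}$ centered at~$p_j$. On $B(p_j,\La/4)$, let $\beta_j$ be the primitive of $*d\phi_j$ given by radial integration, and set $c_j:=(\beta_j,\phi_j-m_j)$. By Proposition~\ref{P.max} and the harmonicity of $\phi_j$,
\begin{equation}\label{c}
\|c_j\|_{C^3(B(p_j,2R))}\leq CR/\La=Ce^{-R}\,.
\end{equation}
On the punctured ball, which is simply connected, the abelian pairs $\bA_{\rm ab}$ and $\bA_{j,\rm ab}+c_j\tau$ have the same curvature and the same Higgs field. They are thus isomorphic, and we identify them. This extends $\RR\tau\oplus V$ to an $SO(3)$ bundle over $\RR^3$, which is necessarily trivial.

Define $\bA_0=(A_0,\Phi_0)$ to be $\bA_{\rm ab}$ on $\{\rho\geq2R\}$, and
\[
\bA_0:=\bA_j+\big(1-\chi(r_j/R)\big)(c_j\tau-w_j)\qquad\text{on }B(p_j,2R)\,.
\]
By~\eqref{w} and~\eqref{c}, its error $\fe$ is supported in $\{R\leq\rho\leq2R\}$ and $\|\fe\|_{C^1}\leq Ce^{-R}$. Proposition~\ref{P.max} shows that $F_{A_0}$ and $d_{A_0}\Phi_0$ are bounded in~$C^1$. The field $\Phi_0$ is a multiple of $\tau$, and
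\begin{equation}\label{Phi0}
\tfrac14\leq|\Phi_0|\leq C\rho\quad\text{if }\rho\geq1\,,\qquad |\Phi_0|\leq C\quad\text{if }\rho\leq3R\,.
\end{equation}
We write $D:=D_{\bA_0}$. On $\{\rho\geq1\}$ the pair $\bA_0$ differs from an abelian pair by $O(e^{-\rho})$. Hence, for any $\RR^4$-valued function~$v$,
\begin{equation}\label{par}
D(v\tau)=(\cD v)\tau+O(e^{-\rho}|v|)\qquad\text{on }\{\rho\geq1\}\,.
\end{equation}

\subsection{Step 2: an approximate inverse}

Let $\cX$ be the Banach space of measurable sections with finite norm $\|g\|:=\|e^{\rho/4}g\|_{L^\infty}$. We claim that there is a linear map $G:\cX\to W^{1,4}_{\rm loc}$ such that
\begin{equation}\label{G}
|Gg|\leq CS\|g\|\,,\qquad |(Gg)^\perp|\leq Ce^{-\rho/4}\|g\|\,,\qquad \|DGg-g\|\leq \frac CR\|g\|\,.
\end{equation}

Assume that $\|g\|=1$. Up to a null set, $g=g_\infty+\sum_jg_j$, where
\[
g_\infty:=1_{\{\rho>R/2\}}\,g^\perp\,,\qquad g_j:=1_{\{r_j=\rho\}}\,(g-g_\infty)\,.
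\]
Let $a_\infty$ be the solution that Lemma~\ref{L.ext} assigns to $g_\infty$. On $B(p_j,R)$ we have $\bA_0=\bA_j$, and outside $B(p_j,R/2)$ the section $g_j$ is just a function times~$\tau$. We can therefore regard $g_j$ as a section of the bundle of $\bA_j$ on all of~$\RR^3$, with $|g_j|\leq e^{-r_j/4}$. Let $a_j$ be the solution of $D_{\bA_j}a_j=g_j$ given by Lemma~\ref{L.core}. With the cutoff functions
\[
\zeta_\infty:=1-\sum_i\chi(4r_i/R)\,,\qquad \zeta_j:=\chi(2r_j/R)\,,\qquad \xi_j:=1-\sum_{i\neq j}\chi(r_i)\,,
\]
we set
\[
Gg:=\zeta_\infty a_\infty+\sum_j\tilde a_j\,,\qquad \tilde a_j:=\zeta_ja_j^\perp+\xi_ja_j^\parallel\tau\,.
\]
Observe that $\tilde a_j=a_j$ on $B(p_j,R/2)$, and that only the function $a_j^\parallel$ is used outside $B(p_j,R)$. The first two bounds in~\eqref{G} are immediate from the lemmas.

To prove the third, note that $\zeta_\infty g_\infty=g_\infty$ and $|\nabla\zeta_\infty|\leq C/R$, and that $|\bA_0-\bA_{\rm ab}|\leq Ce^{-R/4}$ on the support of $\zeta_\infty$. Therefore
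\[
|D(\zeta_\infty a_\infty)-g_\infty|\leq CR^{-1}e^{-\rho/4}\,.
\]
Next, $D\tilde a_j=g_j$ on $B(p_j,R/2)$. Outside this ball $g_j^\perp=0$, so by~\eqref{w} the equation for $a_j$ splits as
\[
\cD a_j^\parallel=g_j^\parallel+O(e^{-r_j})\,,\qquad D_{\bA_{j,\rm ab}}a_j^\perp=O(e^{-r_j})\,.
\]
We combine this with~\eqref{par} and the relations $\xi_jg_j=g_j$, $|\nabla\xi_j|\leq Ce^{-\rho}$ and $|\nabla\zeta_j|\leq C/R$. The result is
\[
|D\tilde a_j-g_j|\leq C\,1_{\{r_j\geq R/2\}}\Big(R^{-1}e^{-r_j/4}1_{\{r_j\leq R\}}+e^{-r_j}+e^{-\rho}r_j^{-3}\Big)\,.
\]
As $j$ varies, the first terms have disjoint supports, on which $r_j=\rho$. The other two are at most $Ce^{-\rho/4}r_j^{-3}$. Summing over $j$ by means of~\eqref{sums}, we obtain the bound $CR^{-1}e^{-\rho/4}$, and~\eqref{G} follows.

\subsection{Step 3: the nonlinear equation}

The section $a:=Gg$ solves~\eqref{nonlin} for the pair $\bA_0$ if
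\begin{equation}\label{fix}
g=-\fe-(DGg-g)-Q(Gg,Gg)\,.
\end{equation}
By~\eqref{Q}, \eqref{sums} and~\eqref{G}, we have $\|Q(Gg,Gg')\|\leq C\|g\|\|g'\|$. Step~1 gives $\|\fe\|\leq C_0e^{-R/2}$. Hence, for large $R$, the right-hand side of~\eqref{fix} is a contraction of the ball of radius $2C_0e^{-R/2}$ in~$\cX$. The fixed point yields a solution $a=(b,\varphi)$, which is smooth by elliptic regularity. With $\eta:=e^{-R/2}$, it satisfies
\begin{equation}\label{a}
|a|\leq C\eta S\,,\qquad |a^\perp|\leq C\eta e^{-\rho/4}\,.
\end{equation}
Set $(A,\Phi):=\bA_0+a$. For each fixed configuration, $|\Phi|=\phi+O(|x|^{-3})$ at infinity, so this is a monopole of mass $M$ and charge~$N$.

Let us also show that
\begin{equation}\label{C1}
|\nabla_{A_0}a|\leq C\eta\,.
\end{equation}
We write the equation as
\begin{equation}\label{boot}
\cD_{A_0}a=-[\Phi_0,a^\perp]-Q(a,a)-\fe\,.
\end{equation}
The right-hand side is $O(\eta)$ by~\eqref{Phi0} and~\eqref{a}, so the local $W^{1,4}$ norms of $a$ are $O(\eta)$. On $\{\rho>2R\}$ the pair $\bA_0$ is abelian. The perpendicular part of~\eqref{boot} then shows that, on $\{\rho\geq2R+2\}$, the local $W^{1,4}$ norms of $a^\perp$ are $O(\eta\rho e^{-\rho/4})$. Using~\eqref{Phi0} again, the right-hand side of~\eqref{boot} is locally $O(\eta)$ in $W^{1,4}$. Thus $a$ is locally $O(\eta)$ in $W^{2,4}$, which implies~\eqref{C1}.

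\subsection{Step 4: properties of the solution}

The functions $|\Phi_0|$ and $\phi+\rho^{-1}$ are bounded on $\{\rho\leq2R\}$ and differ by $\rho^{-1}$ elsewhere. Moreover,
\[
d_A\Phi=d_{A_0}\Phi_0+d_{A_0}\varphi+[b^\perp,\Phi_0]+[b,\varphi]
\]
is bounded. This proves item~(i).

For large $R$, \eqref{Phi0} and~\eqref{a} exclude zeros in $\{\rho\geq1\}$. On the closure of $B(p_j,1)$, the field $\Phi$ is $O(\eta)$-close in $C^1$ to a translate of one of the embeddings $\Phi^m$, $m\in[1,3]$. These form a compact family, so item~(ii) holds if $R$ is large. We now fix~$R$.

On $\{\rho>2R\}$, the parallel part of the equation is $\cD a^\parallel=-Q(a,a)^\parallel=O(e^{-\rho/2})$. Applying $\cD$, we see that $\Delta\varphi^\parallel$ is the divergence of a vector field of size $O(e^{-\rho/2})$. In the same region $|\Phi|=\phi+\varphi^\parallel+O(e^{-\rho/2})$, and $\phi$ is harmonic. Testing the positive measure $\Delta|\Phi|$ against a bump function supported in $B(x,2)$, we get
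\[
\int_{B(x,1)}\Delta|\Phi|\leq Ce^{-\rho(x)/2}\qquad\text{if }\rho(x)\geq2R+2\,.
\]
For $t\geq2R+3$, integration in $x$ gives
\[
\int_{\{\rho\geq t\}}\Delta|\Phi|\leq C\sum_j\int_{\{r_j\geq t-1\}}e^{-r_j/2}\,dx\leq CNe^{-t/4}\,.
\]
For smaller $t$, item~(iii) holds because $\Delta|\Phi|$ has total mass $4\pi N$. This proves Theorem~\ref{T.glue}.

\subsection{Proof of Lemma~\ref{L.core}}\label{SS.lem}

We first solve $L_{\bA^m}u=g$ on large balls with zero boundary values. Kato's inequality gives $-\Delta|u|\leq|g|$, so $|u|\leq C(1+r)^{-1}$ independently of the ball. In the limit we obtain a solution on $\RR^3$ with the same bound. It is the only one that tends to~$0$, again by Kato's inequality, so it depends linearly on~$g$. Interior estimates show that $u\in W^{2,4}_{\rm loc}$ and $|\nabla_{A^m}u|\leq C$.

For $r\geq1$, replacing $\bA^m$ by $\bA^m_{\rm ab}$ in the equation produces an error $O(e^{-r})$. Denoting the abelian connection by $\nabla$, we infer that
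\[
|\Delta u^\parallel|\leq Ce^{-r/4}\,,\qquad \big|\big(\nabla^*\nabla+(m-r^{-1})^2\big)u^\perp\big|\leq Ce^{-r/4}\,.
\]
For $r\geq2$ we have $(m-r^{-1})^2\geq\frac14$ and $(-\Delta+\frac14)e^{-r/4}\geq\frac3{16}e^{-r/4}$. The comparison principle and interior estimates then give
\begin{equation}\label{uperp}
|u^\perp|+|\nabla u^\perp|\leq Ce^{-r/4}\qquad\text{for }r\geq1\,.
\end{equation}
After cutting it off near the origin, $u^\parallel$ is the Newtonian potential of a density of size $O(e^{-r/4})$. Let $q\in\RR^4$ be the integral of this density, which is bounded and linear in~$g$. We expand the kernel where $|y|\leq|x|/2$, the remaining region being exponentially small, and obtain
\begin{equation}\label{dipole}
\nabla u^\parallel=q\,\nabla(r^{-1})+O(r^{-3})\,.
\end{equation}

The first term in~\eqref{dipole} is the dipole. To remove it, we use that $L_{\bA^m}\Phi^m=0$ and set
\[
a:=D_{\bA^m}^*(u+q\otimes\Phi^m)\,.
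\]
This section is bounded, and $D_{\bA^m}a=g$ by~\eqref{weitz}. For $r\geq1$,
\[
a=\cD\big(u^\parallel+q|\Phi^m|\big)\,\tau+D_{\bA^m_{\rm ab}}^*u^\perp+O(e^{-r})\,.
\]
Since $\nabla|\Phi^m|=-\nabla(r^{-1})+O(e^{-r})$, the first term is $O(r^{-3})$ by~\eqref{dipole}. The second is $O(e^{-r/4})$ by~\eqref{uperp}, and the lemma follows.

\section{Walls of optimal thickness}\label{S.upper}

From now on $\ell:=N^{-1/2}$, and the constants may depend on~$\Si$ but not on~$N$.

\subsection{Proof of Theorem~\ref{T.upper}}

The theorem is a consequence of Theorem~\ref{T.glue} and the following discretization of $\mu$, which we prove in Section~\ref{SS.points}.

\begin{proposition}\label{P.points}
For all large $N$ there are points $x_1,\dots,x_N\in\RR^3$ such that:
\begin{enumerate}
\item The Hausdorff distance between $\{x_1,\dots,x_N\}$ and $\Si$ is at most $C\ell$.
\item $\sum_{i\neq j}|x_i-x_j|^{-3}\leq C\ell^{-3}$ for all $j$.
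\item If $x\in\RR^3$ and $x_j$ is closest to $x$, then
\[
\bigg|\frac1N\sum_{i\neq j}\frac1{|x-x_i|}-U(x)\bigg|\leq C\ell\,.
\]
\end{enumerate}
\end{proposition}

As $U$ is Lipschitz and equals $1$ on $\Si$, items (i) and (iii) imply that
\[
\Big|\sum_{i\neq j}|x_i-x_j|^{-1}-N\Big|\leq C\sqrt N\,.
\]
For a constant $T$, we set
\[
\lambda:=T\sqrt N\,,\qquad p_j:=\lambda x_j\,,\qquad M:=\frac N\lambda+2\,.
\]
Then $|m_j-2|\leq C/T$ and $\sum_{i\neq j}|p_i-p_j|^{-3}\leq C/T^3$. We can therefore fix $T$, independently of $N$, so that the configuration is $\La$-admissible.

Let $(A',\Phi')$ be the monopole given by Theorem~\ref{T.glue}. By item (i) of that theorem and item (iii) of the proposition,
\[
|\Phi'(\lambda x)|=M-\frac N\lambda U(x)+O(1)=Mh_\Si(x)+O(1)
\]
uniformly in $x$. We normalize it by setting $\Phi(x):=\lambda'\Phi'(\lambda'x)$, where $\lambda':=N/M$. Note that $1/M=O(\ell)$ and $\lambda'/\lambda=1+O(\ell)$. Since $|x||\nabla h_\Si(x)|$ is bounded,
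\[
h(x)=h_\Si(\lambda'x/\lambda)+O(\ell)=h_\Si(x)+O(\ell)\,,
\]
which is item~(i) of Theorem~\ref{T.upper}.

The rescaled centers are $p_j/\lambda'=x_j+O(\ell)$. Hence $\dist(x,\Si)\geq t\ell$ implies $\rho(\lambda'x)\geq c(t-C)$. As $\sigma$ is the image of $\Delta|\Phi'|/4\pi N$ under the rescaling, item~(ii) follows from Theorem~\ref{T.glue}(iii). The zeros of $\Phi$ lie within $1/\lambda'$ of the centers, which are $\La/\lambda'$ apart or more, and this gives item~(iii). Finally, $|F_A|\leq C\lambda'^2\leq CN$, which completes the proof.

\subsection{Proof of Proposition~\ref{P.points}}\label{SS.points}

We replace small pieces of $\mu$ by their centers of mass, a classical device in the approximation of subharmonic functions (cf.~\cite{Y}). We then separate the resulting points by moving them in the normal direction.

\subsubsection*{Step 1: Choice of the points}

We use the following theorem of Gigante and Leopardi~\cite[Theorem 2]{GL}: for all large $N$, a connected Ahlfors $d$-regular metric measure space of finite measure can be partitioned into $N$ sets of equal measure and diameter $O(N^{-1/d})$. Thus $\Si$ is the disjoint union of sets $\Si_1,\dots,\Si_N$ with $\mu(\Si_i)=\ell^2$ and diameter at most~$C\ell$.

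Let $z_i\in\RR^3$ be the center of mass of $\mu|_{\Si_i}$. Pick $y_i\in\Si_i$ and let $n_i$ be the outer unit normal at~$y_i$. We take
\[
x_i:=z_i+t_i\ell\,n_i\,,\qquad t_i\in[0,K]\,,
\]
for a constant $K$. Suppose that $|x_i-x_j|<\ell$ for some values of $t_i$ and $t_j$. Then $y_i+t_i\ell n_i$ and $y_j+t_j\ell n_j$ are at distance at most $C\ell$. The nearest point projection is $2$-Lipschitz near $\Si$, so $|y_i-y_j|\leq2C\ell$ once $N$ is large in terms of~$K$. By~\eqref{frost}, for each $j$ this can happen for at most $k_0$ indices~$i$, where $k_0$ does not depend on~$K$.

We set $K:=2k_0+1$ and choose $t_1,t_2,\dots$ in turn. At most $k_0$ of the earlier points restrict the choice of $t_j$, and each excludes an interval of length at most~$2$. We can thus arrange that $|x_i-x_j|\geq\ell$ for all $i\neq j$.

Fix $C_1\geq1$ such that $\Si_i\subset B_i:=B(x_i,C_1\ell)$ for all $i$. Item~(i) is then clear. By~\eqref{frost}, a ball of radius $s\geq\ell$ contains at most $C(s/\ell)^2$ of the points. Summing over dyadic values of $s$ gives item~(ii).

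\subsubsection*{Step 2: The nearby points}

Fix $x$ and let $s_i:=|x-x_i|$. We call an index \emph{near} if $s_i\leq2C_1\ell$ and \emph{far} otherwise. The number of near indices is bounded, and $s_i\geq\ell/2$ for $i\neq j$. The near indices thus contribute $O(\ell)$ to the average in item~(iii). By~\eqref{frost}, their cells contribute $O(\ell)$ to $U(x)$. If $j$ is far, the omitted term $\ell^2/s_j$ is also $O(\ell)$. It therefore suffices to prove that
\begin{equation}\label{far}
\sum_{i\text{ far}}\bigg|\frac{\ell^2}{s_i}-\int_{\Si_i}\frac{d\mu(y)}{|x-y|}\bigg|\leq C\ell\,.
\end{equation}

\subsubsection*{Step 3: The distant points}

If $i$ is far, $|x-y|$ is comparable to $s_i$ for $y\in B_i$. We expand $|x-y|^{-1}$ to first order at $z_i\in B_i$. The linear term integrates to zero over $\Si_i$, and $x_i-z_i$ is parallel to $n_i$. Hence the $i$th term in~\eqref{far} is at most
\[
C\ell^3\,\frac{|n_i\cdot(x-z_i)|+\ell}{s_i^3}\,.
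\]
Let $x'\in\Si$ be closest to $x$ and put $\delta:=|x-x'|$. Since $\Si$ is smooth and compact, $|n_i\cdot(x'-y_i)|\leq C|x'-y_i|^2\leq Cs_i^2$. It follows that
\[
|n_i\cdot(x-z_i)|\leq\delta+Cs_i^2+C\ell\,.
\]
On the far cells we have $|x-y|\geq s:=\max(\delta,\ell)$. The sum in~\eqref{far} is therefore at most
\[
C\ell\int_{\{|x-y|\geq s\}}\Big(\frac s{|x-y|^3}+\frac1{|x-y|}\Big)\,d\mu(y)\,.
\]
The first summand has bounded integral by~\eqref{frost}, and the integral of the second is at most $U(x)\leq1$. This proves~\eqref{far} and the proposition.

\section{Absence of thinner walls: proof of Theorem~\ref{T.lower}}\label{S.lower}

Let $J:=\int h\,d\mu$. Since $h_\Si$ is Lipschitz and vanishes on $\Si$, we have $J\leq\sup|h-h_\Si|$ and, by~\eqref{recip}, $J\leq C\,\cW(A,\Phi)$. It is thus enough to prove that $J\geq c\ell$. We argue by contradiction, and consider a sequence of normalized monopoles with $N\to\infty$ and $J=o(\ell)$. The idea is that the jump of $|\nabla h_\Si|$ across $\Si$ would then persist at the scale $\ell$, where the solutions are uniformly smooth.

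\subsection{Step 1: rescaling at a good point}

By~\eqref{energy}, the positive measure
\[
\Big(\frac{|F_A|^2}{N^2}-|\nabla h|^2+|\nabla h-\nabla h_\Si|^2\Big)dx+h\,\mu
\]
has mass $(8\pi+1)J=o(\ell)$. There are at least $c\ell^{-2}$ disjoint balls of radius $\ell$ centered on~$\Si$, so one of them, $B(z,\ell)$, has measure $o(\ell^3)$. After passing to a subsequence, $z$ converges to some $z_\infty\in\Si$, with outer normal~$n$.

Let $(\tilde A,\tilde\Phi)$ be the rescaled solution on the unit ball $B$, with $\tilde\Phi(y):=\ell\,\Phi(z+\ell y)$. At corresponding points,
\[
|\tilde\Phi|=\frac h\ell\,,\qquad \nabla|\tilde\Phi|=\nabla h\,,\qquad |F_{\tilde A}|=\frac{|F_A|}N\,.
\]
The vector fields $(\nabla h_\Si)(z+\ell y)$ converge in $L^2(B)$ to $\gamma\,1_{\{y\cdot n>0\}}\,n$, where $\gamma:=4\pi f(z_\infty)>0$. By the choice of the ball, $\nabla|\tilde\Phi|$ has the same limit, and
\begin{equation}\label{jump}
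|F_{\tilde A}|^2\to\gamma^2\,1_{\{y\cdot n>0\}}\qquad\text{in }L^1(B)\,.
\end{equation}
In addition, the integral of $|\tilde\Phi|$ over the rescaled surface $B\cap\ell^{-1}(\Si-z)$ tends to~$0$. These surfaces converge smoothly to a flat disk, so the trace and Poincar\'e inequalities bound $|\tilde\Phi|$ in $L^2(B)$. Being subharmonic, $|\tilde\Phi|$ is then uniformly bounded on $B(0,\frac12)$.

\subsection{Step 2: regularity of the rescaled solutions}

Uhlenbeck's theorem~\cite[Theorem 1.3]{U} implies that a connection on the unit ball of $\RR^3$ whose curvature is small enough in $L^2$ has a gauge in which $d^*A=0$ and $\|A\|_{H^1}\leq C$. By~\eqref{jump}, the scale invariant quantity $s\int_{B(0,s)}|F_{\tilde A}|^2$ is as small as we like for some fixed $s<\frac12$. We may therefore assume that $d^*\tilde A=0$ on $B(0,s)$ and that $v:=(\tilde A,\tilde\Phi)$ is bounded in $L^6(B(0,s))$.

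In this gauge the equations read $\cD v=-Q(v,v)$. On successively smaller balls, interior estimates bound $v$ in $W^{1,3}$, then in $W^{1,p}$ for all finite $p$, and then in $C^2$. Hence the functions $|F_{\tilde A}|^2$ are bounded and equicontinuous near the origin. This contradicts~\eqref{jump}, and Theorem~\ref{T.lower} follows.

\section{Charge growth and curvature}\label{S.curv}

We close with a consequence that does not refer to any surface. It determines, up to a constant, how flat a monopole of given mass and charge can be.

\begin{corollary}
There is a constant $C$ such that, for all large $N$,
\[
\frac1{4N}\leq\inf\|F_A\|_{L^\infty(\RR^3)}\leq\frac CN\,,
\]
where the infimum is taken over all monopoles of unit mass and charge $N$.
\end{corollary}

\begin{proof}
Passing from mass $N$ to unit mass divides the curvature by $N^2$, so the upper bound is Theorem~\ref{T.upper}(iv). The lower bound is essentially~\cite[Theorem 1.2]{T}. Indeed, let $p$ be a zero of the Higgs field of a normalized monopole. The mean of $U^\sigma$ on $\partial B(p,2)$ is at most $\frac12$, so $h\geq\frac12$ somewhere on this sphere. Therefore $\sup|F_A|\geq N\sup|\nabla h|\geq N/4$.
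\end{proof}

\end{document}
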